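# Every small-biased set of directions gives a sound line-point test

Claude

*Autonomous unpublished manuscript*

**Abstract.** The line-point low-degree test on $\mathbb F_q^m$ cannot be sound below the *bias* of its directions, which is the largest fraction of them lying in a hyperplane. We show that over prime fields this is the only obstruction, up to polynomial factors. If the bias is at most $\varepsilon^{C}$ and $q\ge k/\varepsilon^{C}$, then the degree-$k$ test has a list-decoding analysis with error $\varepsilon$. The directions need no other structure, and neither condition depends on $m$. In particular, $m\cdot\mathrm{poly}(1/\varepsilon)$ directions suffice, which is optimal in $m$.

The theorem also holds over every field of characteristic at least $\varepsilon^{-C}$ and size at least $k^2/\varepsilon^C$. For these fields it extends the bivariate theorem of Harsha, Kopparty, Kumar, Saptharishi and Sudan to all dimensions. We show that the assumption on the characteristic is necessary: in characteristic $p$, directions of arbitrarily small bias can accept, with probability $1/p$, a function far from all low-degree polynomials, even over arbitrarily large fields.

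## 1 Introduction

In this paper we ask which sets of directions make the line-point test sound in the high-error regime. Over prime fields, the answer in every dimension is that the directions must not concentrate on a hyperplane. In small characteristic this criterion fails.

Let $\mathbb F$ be a field of size $q$ and characteristic $p$. The line-point test of Rubinfeld and Sudan [RS96] is given a function $f\colon\mathbb F^m\to\mathbb F$ and, for each line $\ell$, a polynomial $g_\ell$ on $\ell$ of degree at most $k$. It picks a line $\ell$ and a point $x\in\ell$ at random, and accepts if $g_\ell(x)=f(x)$. A *high-error* analysis shows that even a small acceptance probability forces $\mathrm{agree}(f,P):=\Pr_x[f(x)=P(x)]$ to be noticeable for some low-degree polynomial $P$.

For uniformly random lines, the first such analysis is due to Arora and Sudan [AS03]. Harsha, Kumar, Saptharishi and Sudan [HKSS24] reduced the field size to $k/\mathrm{poly}(\varepsilon)$. Dao, Kominers, Thaler and Zheng [DKTZ26] obtained the threshold $(k/q)^{1/3}$.

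**Derandomized low-degree tests.** Short PCPs call for tests that use few lines. Given a distribution $\nu$ on directions, the *$\nu$-test* picks $v\sim\nu$ and a uniform $x$, and uses the line $x+\mathbb Fv$. Define
$$\mathrm{bias}(\nu):=\max\{\nu(H): H\subset\mathbb F^m\text{ a linear hyperplane}\}.$$
A set that is $\lambda$-biased in the usual Fourier sense has bias at most $\lambda+1/q$.

Small bias is necessary. If the linear form $\phi$ defines the heaviest hyperplane, then $\phi^{mk+1}$ passes with probability at least $\mathrm{bias}(\nu)$. Yet its agreement with every polynomial of degree at most $mk$ is at most $(mk+1)/q$.

Ben-Sasson, Sudan, Vadhan and Wigderson [BSVW03] showed that small bias is also sufficient when the acceptance probability is close to $1$. Their requirements on the bias and the field depend on $m$, and they obtain a polynomial of degree $mk$. Much less is known in the high-error regime:

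- Moshkovitz and Raz [MR08] derandomized the plane test of Raz and Safra [RS97], using exponentially many directions in $m$.
- Harsha, Kopparty, Kumar, Saptharishi and Sudan [HKKSS26] analyzed lines for $m=2$ and $q\ge k^2/\mathrm{poly}(\varepsilon)$. They left open both higher dimensions and smaller fields of large characteristic.
- High-error tests for codes on specially constructed subsets of $\mathbb F^m$, due to Ben Yaacov, Dikstein and Liu, are announced in [DOV26].

The basic question is therefore the following.

> *Is small bias enough for a high-error analysis of the line-point test, in every dimension?*

Earlier analyses rely on having many test directions inside a subspace of small dimension. A small-biased set need not provide them. For example, any $m$ of the vectors $(1,a,\dots,a^{m-1})$ are linearly independent. On the span of fewer than $m$ of them, the test is just the axis-parallel test, whose bias is at least $1/2$.

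### 1.1 Our results

Call $\mathbb F$ *$(\xi,k)$-large* if
$$p\ge k/\xi,\qquad\text{or}\qquad p\ge1/\xi\ \text{ and }\ q\ge k^2/\xi .$$
For a set $S$ of directions, let $\mathcal C_k(S)$ be the space of functions that have degree at most $k$ on every line with direction in $S$. If $S$ contains a basis, these functions are polynomials of individual degree at most $k$ in that basis, and so have total degree at most $mk$.

**Small bias suffices.**

**Theorem 1.1.** *There are absolute constants $c<C$ such that the following holds for all $m\ge2$, $k\ge1$ and $\varepsilon\in(0,1/2]$. Let $\mathbb F$ be $(\varepsilon^C,k)$-large and let $\mathrm{bias}(\nu)\le\varepsilon^C$. For every $f$ and $(g_\ell)$, there are at most $\varepsilon^{-c}$ polynomials $P_i\in\mathcal C_k(S_i)$, with $\nu(S_i)\ge\varepsilon^c$, such that in the $\nu$-test*
$$\Pr\big[\,g_\ell(x)=f(x)\ \text{ and }\ g_\ell\ne P_i|_\ell\text{ for all }i\,\big]\le\varepsilon .$$
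*Each $P_i$ has total degree at most $mk$. If the test accepts with probability $a>2\varepsilon$, then $\mathrm{agree}(f,P_i)\ge a-2\varepsilon$ for some $i$.*

We make three remarks.

- The theorem is meaningful even when $q$ is fixed and $m\to\infty$. The space $\mathcal C_k(S_i)$ has dimension at most $(k+1)^m$ and relative distance close to $1$ (Lemma 3.1).
- It characterizes the functions that pass, up to polynomial factors. Indeed, agreement $a$ with a member of $\mathcal C_k(S)$ gives acceptance probability at least $a\,\nu(S)$.
- We have not optimized the exponents. We leave open the case of non-prime fields of subquadratic size whose characteristic lies between $\varepsilon^{-C}$ and $k\varepsilon^{-C}$.

**Corollary 1.2.** *For every $m\ge 2$ and every prime $q\ge k/\varepsilon^{O(1)}$, the conclusion of Theorem 1.1 holds for some multiset of $m/\varepsilon^{O(1)}$ directions. If also $q\ge m/\varepsilon^{O(1)}$, it holds for any set of that many directions of the form $(1,a,\dots,a^{m-1})$.*

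Fewer than $m$ directions have bias $1$, so the dependence on $m$ is optimal. The test uses $\log|\mathbb F^m|+\log m+O(\log\frac1\varepsilon)$ random bits.

**Small bias does not suffice in small characteristic.** The counterexamples of [HKKSS26] disappear once $q\ge k^2/\mathrm{poly}(\varepsilon)$. In high dimension there are examples that persist.

**Theorem 1.3.** *Let $p$ be prime, $k=p^s$, and $n\ge2s+4$ even. Put $q=p^n$ and $m=n-s-1$. There are a distribution $\nu$ with $\mathrm{bias}(\nu)\le1/k$ and a function $f$ that passes the $\nu$-test with probability at least $1/p$, although $\mathrm{agree}(f,P)\le q^{-1/2}$ for all $P$ of degree less than $\sqrt q$.*

So in characteristic $2$, no field size polynomial in $m$, $k$ and $1/\varepsilon$ makes the bivariate theorem of [HKKSS26] extend to all small-biased sets.

**The total degree.** With $r$ directions and $k\ge 4\ln r$, the degree $mk$ is optimal up to a factor $O(\log r)$. More pseudorandom directions, including uniform ones, give degree $k$.

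**Proposition 1.4.**
*(a) If $|S|=r\ge2$, $d>k$ and $(d+m-1)\ln r<(k+1)(m-1)$, then some nonzero form of degree $d$ has degree at most $k$ on every line with direction in $S$.*

*(b) If every nonzero form of degree at most $2k$ vanishes with $\nu$-probability less than $\varepsilon^c$, then the polynomials in Theorem 1.1 have total degree at most $k$.*

### Organization

Section 2 gives an overview, and Section 3 has the preliminaries. Section 4 proves a bivariate removal lemma. Sections 5–7 use it to find polynomials on subspaces of dimension $\mathrm{poly}(1/\varepsilon)$. Section 8 passes to $\mathbb F^m$ and proves Theorem 1.1 and Corollary 1.2. Section 9 proves Theorem 1.3 and Proposition 1.4.

## 2 Overview of the proofs

**Proof of Theorem 1.1.** The algebraic input concerns two directions. Suppose that a function on a subset of a plane is covered by a few polynomials on each row and each column. After removing a few points, all these polynomials come from bivariate ones (Lemma 4.2).

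This holds for vector-valued functions. We may therefore apply it to the function sending $x$ to the *polynomial* through $x$, and iterate. This attaches to most points of a suitable set a polynomial on the cube $x+\langle u_1,\dots,u_t\rangle$, with total error only polynomial in $t$ (Section 6). The iteration needs most points to be covered in nearly all the directions in use. Section 5 arranges this by a spectral argument.

The main difficulty is that such a polynomial could agree with $f$ on only an $\varepsilon^{t}$ fraction of its cube, for example on a product set. We rule this out in Section 7 by studying the Fourier spectrum of the agreement sets. Small bias first puts noticeable spectral mass on large Fourier coefficients whose frequency has many zero coordinates. Such a frequency gives a function on $\mathbb F^m$ that behaves like a character along most test directions and is constant along many of them. Small bias forces this function to have a popular value. In large characteristic a nontrivial character has no popular value, so the frequency is zero. The mass at frequency zero is exactly the density of agreement.

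Dense agreement gives each point a short list of values, and these lists pass the test with probability close to $1$. The lists need not separate into single-valued functions. This is the obstruction from covers familiar in agreement testing [DD24, BM24]. We encode each list as the monic polynomial having it as its set of roots, correct the coefficients by a low-error analysis, and factor the result one dimension at a time. Sampling keeps the errors from growing with $m$.

**Proof of Theorem 1.3.** As in [HKKSS26], we use the trace. We place its high-degree terms in separate variables and choose directions along which they recombine. Wherever the trace vanishes, they can be replaced by its low-degree terms.

## 3 Notations and preliminaries

### 3.1 Notations

- One nonzero vector is fixed in each direction. We write $v\sim S$ for $\nu$ conditioned on $S$. This distribution has bias at most $\mathrm{bias}(\nu)/\nu(S)$.
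- $\mu$ is the uniform probability measure on $\mathbb F^m$. Inner products and norms refer to it, and $E_vh(x):=\mathbb E_{s\in\mathbb F}\,h(x+sv)$.
- $\chi$ is a nontrivial additive character of $\mathbb F$.
- Polynomials, and members of $\mathcal C_k(S)$, may take values in a finite-dimensional $\mathbb F$-vector space. We identify such a space with an extension field when convenient.
- From Section 5 on, all small parameters are fixed powers of $\varepsilon$, and $a\ll b$ means $a\le b^{C'}$ for a sufficiently large absolute constant $C'$.

### 3.2 Preliminaries

**Lemma 3.1.** *Let $\mathrm{bias}(\nu)\le\lambda$. Every $h\colon\mathbb F^m\to\mathbb C^N$ satisfies*
$$\mathbb E_v\|E_vh\|^2=\mathbb E_v\langle h,E_vh\rangle\le|\mathbb Eh|^2+\lambda\|h\|^2 .$$
*Every nonzero member of $\mathcal C_K(\operatorname{supp}\nu)$ has support of measure at least $1-K/q-\lambda$.*

*Proof.* The projection $E_v$ fixes $\chi(w\cdot x)$ if $w\cdot v=0$ and kills it otherwise. This gives the inequality. For the support $B$, it yields $(1-K/q)\mu(B)\le\mu(B)^2+\lambda\mu(B)$. ∎

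**Lemma 3.2 (Johnson bound).** *If $tk/q\le\delta^2/4$, then at most $2/\delta$ polynomials of individual degree at most $k$ agree with a given partial function on a $\delta$ fraction of $\mathbb F^t$.*

**Lemma 3.3 (Polishchuk–Spielman [PS94]).**

*(a) Let $A,B$ be bivariate polynomials over a field, of individual degree at most $D$, where $D\ge k$. Suppose that on $N$ rows and on $N$ columns, $B$ equals $A$ times a polynomial of degree at most $k$. If $N/D$ exceeds an absolute constant, then $B=AP$ with $P$ of individual degree at most $k$.*

*(b) Let $K\le q/10$. Suppose that two functions on $\mathbb F^2$, one of degree at most $K$ on all rows and the other on all columns, differ on at most a $1/100$ fraction of points. Then a polynomial of individual degree at most $K$ equals both outside a $1/25$ fraction of points.*

The next lemma is a variant of the threshold-rank comparisons in [BHSV25, AHRS25], and uses the same tensoring idea.

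**Lemma 3.4.** *Let $\mathrm{bias}(\nu)\le\lambda\le\theta^2/2$. If $W$ is symmetric and $0\le W\le\mathbb E_vE_v$ entrywise, then at most $2/\theta^2$ eigenvalues of $W$ are at least $\theta$.*

*Proof.* Take $N$ real orthonormal eigenfunctions with such eigenvalues, and let $z_x\in\mathbb R^N$ list their values at $x$. Put $\Phi_x=z_x\otimes z_x/|z_x|$, with $\Phi_x=0$ if $z_x=0$. For independent $x,y$, the AM–GM inequality and orthonormality give
$$|\mathbb E\Phi|^2=\mathbb E\frac{\langle z_x,z_y\rangle^2}{|z_x||z_y|}\le\mathbb E\frac{\langle z_x,z_y\rangle^2}{|z_x|^2}\le1 .$$
For $y=x+sv$, Cauchy–Schwarz and Lemma 3.1 give
$$(\theta N)^2\le(\mathbb E|\langle z_x,z_y\rangle|)^2\le\mathbb E\langle\Phi_x,\Phi_y\rangle\cdot\mathbb E|z_x||z_y|\le(1+\lambda N)N .$$
Hence $N\le1/(\theta^2-\lambda)$. ∎

## 4 From lines to planes

### 4.1 Consistent roots on parallel lines

The first case of the next lemma is essentially the lifting lemma of [HKKSS26]. The second case allows fields of linear size.

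**Lemma 4.1.** *Let $\mathbb K$ be any field of characteristic $p$. Let $Q\in\mathbb K[X,Y,Z]$ be irreducible, with $1\le d:=\deg_ZQ<p$ and with degree at most $D$ in $X$ and in $Y$, where $D\ge dk$. Suppose that $h(X)$, and $g_a(Y)$ for $N$ values $a\in\mathbb K$, have degree at most $k$ and satisfy*
$$Q(X,0,h)=0,\quad Q(a,Y,g_a)=0,\quad g_a(0)=h(a),\quad\partial_ZQ(a,0,h(a))\ne0 .$$
*If $N>8D^2$, or if $p>2dD$ and $N>16d^4D$, then $d=1$.*

*Proof when $N>8D^2$.* Write $Q(X,Y,h+Z)=\sum c_{ij}(X)Y^iZ^j$. Then $c_{00}=0$ and $\deg c_{ij}\le2D$. With $\Delta=c_{01}$, put
$$Q'=\Delta^{-2}Q(X,\Delta^2Y,h+\Delta Z)=Z+\sum_{(i,j)\ne(0,1)}c_{ij}\Delta^{2i+j-2}Y^iZ^j .$$
By induction on $i$, the power series root $\sum_{i\ge1}z_iY^i$ of $Q'$ has $z_i\in\mathbb K[X]$ and $\deg z_i\le2D(2i-1)$. Let $U$ be its truncation after $Y^k$.

The coefficient of $Y^i$ in $Q'(X,Y,U)$ obeys the same degree bound and is zero for $i>2D$. So $Q'(X,Y,U)$ has $X$-degree at most $8D^2$. At each of the $N$ values $a$, uniqueness of power series roots gives $U(a,Y)=(g_a(\Delta(a)^2Y)-h(a))/\Delta(a)$, and thus $Q'(a,Y,U(a,Y))=0$. Hence $Q'(X,Y,U)=0$. So $Q$ has a root in $\mathbb K(X,Y)$, and $d=1$.

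*Proof in the second case.* The surface $Q=0$ has a smooth $\mathbb K$-point, so $Q$ is absolutely irreducible. We may thus take $\mathbb K$ algebraically closed. Normalize $\mathbb P^1\times\mathbb P^1$ in the function field of this surface. The resulting cover is tamely ramified because $d<p$. Let $\Sigma$ be its minimal resolution and $\pi\colon\Sigma\to\mathbb P^1\times\mathbb P^1$ the projection. The pullbacks $V,H$ of a vertical and a horizontal line satisfy $V^2=H^2=0$ and $V\cdot H=d$.

*The ramification divisor.* Let $R\sim K_\Sigma+2V+2H$ be the effective divisor of the Jacobian of $\pi$. We claim that $R$ is nef. An integral curve $\Gamma$ with $R\cdot\Gamma<0$ has $\Gamma^2<0$ and $K_\Sigma\cdot\Gamma<0$, so it is a $(-1)$-curve. Then $(V+H)\cdot\Gamma=0$, so $\pi$ contracts $\Gamma$, contrary to minimality.

Let $B$ be the support of $\pi_*R$. By tameness, $B\le\pi_*R\le dB$. The curve $B$ lies in the union of $\mathrm{Res}_Z(Q,\partial_ZQ)=0$ and the two lines at infinity, so it has degree at most $2dD$ in each variable. Put $b_1=R\cdot V$ and $b_2=R\cdot H$, so that $b_2\le2d^2D$.

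The divisor $\pi^*\pi_*R-R$ has effective non-exceptional part and meets every exceptional curve non-positively. Such a divisor is effective, by the negativity lemma [KM98, Lemma 3.39]. Hence $R\le d\,\pi^*B$.

*The curves given by the roots.* Write the affine equation of $B$ as $\phi_0(X)\phi(X,Y)$, where $\phi$ has no factor in $\mathbb K[X]$. Discard those $a$ at which $\phi_0$ or the leading $Y$-coefficient of $\phi$ vanishes. This leaves $N'\ge N-b_2>0$ values.

The graph of each $g_a$ meets the locus where $Q=0$ is étale over the plane. It therefore gives a curve $C_a\subset\Sigma$ that maps isomorphically onto the line $X=a$. These curves are disjoint, with $C_a\cdot V=0$ and $C_a\cdot H=1$. By adjunction, $n_a:=R\cdot C_a=-C_a^2$.

Let $i_y$ be the intersection multiplicity of $B$ with the line $X=a$ at $y$. Note that $i_\infty\le1$. The point of $C_a$ above $y$ contributes at most $d\,i_y$ to $n_a$. If $i_y=1$, it contributes nothing. Indeed, $B$ is then smooth at $y$, so by Abhyankar's lemma [SGA1, XIII.5] the cover is étale-locally obtained by extracting an $e$-th root of the equation of $B$. Restricting to $C_a$ shows that $e$ divides $i_y=1$. Therefore
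$$n_a\le2d\sum_{y:\,i_y\ge 1}(i_y-1)\le2d\cdot\mathrm{ord}_a\,\mathrm{Res}_Y(\phi,\partial_Y\phi).$$
This resultant is nonzero because $\deg_Y\phi<p$, and it has degree at most $2b_1b_2$. So $n:=\sum_an_a\le4db_1b_2$. (If $\phi$ is constant, then $n=0$.)

*The Hodge index theorem.* The intersection form is negative definite on the numerical classes orthogonal to $V$ and $H$ [Har77, V.1.9]. Two such classes are
$$C'=\sum_aC_a-\frac{N'}dV,\qquad R'=R-\frac{b_2}dV-\frac{b_1}dH .$$
We have $C'^2=-n$ and $C'\cdot R'=n-N'b_1/d$. Since $R$ is nef, $R'^2=R^2-2b_1b_2/d\ge-2b_1b_2/d$. By Cauchy–Schwarz,
$$N'b_1/d\le n+\sqrt{2nb_1b_2/d}\le7db_1b_2 .$$
If $b_1>0$, then $N\le8d^2b_2\le16d^4D$, a contradiction. So $b_1=0$ and $n=0$. Then $C_a-V/d$ has square zero and is numerically trivial. The curve $C_h$ given by $h$ has $C_h\cdot V=1$, so $C_h\cdot C_a=1/d$. This is an integer, so $d=1$. ∎

### 4.2 A removal lemma

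The interpolation step below follows [HKKSS26, DKTZ26].

**Lemma 4.2.** *Let $L\ge1$ be an integer, let $\eta\in(0,1)$, and let $\mathbb F$ be $(\xi,k)$-large, where $\xi$ is a sufficiently large constant power of $\eta/2L$. Let $F$ be a vector-valued function on $A\subseteq\mathbb F^2$. Suppose that the part of $A$ in each row and each column is partitioned into at most $L$ classes. Suppose also that each class $C$ comes with a polynomial $g_C$ on its line, of degree at most $k$, that equals $F$ on $C$.*

*Then there are a set $A'\subseteq A$ with $|A\setminus A'|\le\eta q^2$ and bivariate polynomials $P_x$ $(x\in A')$ of individual degree at most $k$, only $O(L^2/\eta)$ of them distinct, with the following property. If a class $C$ meets $A'$, then $|C\cap A'|>k$, the polynomial $P_x$ is the same for all $x\in C\cap A'$, and it restricts to $g_C$.*

*Proof.* Put $\eta_1=\eta/10L$, $d=2L\lceil10/\eta_1\rceil$ and $D=dk$. Choose $s=dD/2L$ distinct columns at random. Since $Ls(2D+1)<(D+1)^2(d+1)$, some nonzero $Q(X,Y,Z)$ of degrees at most $(D,D,d)$ vanishes on the graphs of all the class polynomials of these columns.

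A row class of size at least $\eta_1q$ has, in expectation, at least $10D$ points in the chosen columns. By Chebyshev's inequality, it has more than $2D$ with probability at least $1-\eta_1$, and then $Q$ vanishes on its graph. So for some choice of columns, $Q(x,F(x))=0$ for all but $\eta q^2/5$ points of $A$. Remove the exceptions.

Let $Q^*$ be the product of the distinct irreducible factors of $Q$ that involve $Z$. Remove the zeros of the other factors and of $\mathrm{Res}_Z(Q^*,\partial_ZQ^*)$, which is nonzero since $d<p$. This costs at most $4dDq$ points. At each remaining $x$, the value $F(x)$ is a simple root of exactly one factor. Call this factor the *label* of $x$.

Let $N$ be a large constant times $d^4D$ if $p\ge k/\xi$, and a large constant times $D^2$ otherwise. As long as some label occurs in some class, but at most $N$ times, remove those occurrences. This costs at most $2LdNq$ points, so the total loss is at most $\eta q^2$.

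Let $Q_1$ be a surviving label. It vanishes on the graph of $g_C$ for every class $C$ in which it occurs, because $N>2D$. In particular, each class has only one label. A row class labelled $Q_1$ and the column classes through its points satisfy the hypotheses of Lemma 4.1, after a translation. So $Q_1$ is linear in $Z$. It occurs in more than $N$ rows and more than $N$ columns, so by Lemma 3.3(a) its root is a polynomial of individual degree at most $k$. Let $P_x$ be the root of the label of $x$. ∎

## 5 Pruning to good points and good directions

Sections 5–8 prove the following proposition, from which Theorem 1.1 follows quickly.

**Proposition 5.1.** *Assume the hypotheses of Theorem 1.1. Let $\mathcal L$ be a set of lines with $\Pr[\ell\in\mathcal L]\ge\varepsilon$, such that $\mathrm{agree}(f|_\ell,g_\ell)\ge\varepsilon$ for all $\ell\in\mathcal L$. Then there are $S^*$ and $P\in\mathcal C_k(S^*)$ such that both $\nu(S^*)$ and $\Pr[\ell\in\mathcal L,\ g_\ell=P|_\ell]$ are at least $\varepsilon^{O(1)}$.*

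Replacing $\varepsilon$ by a fixed power, we may assume that it is smaller than an absolute constant chosen after all the exponents below.

**Setup.** Let $H_v$ be the set of $x$ whose line $\ell$ in direction $v$ belongs to $\mathcal L$ and satisfies $g_\ell(x)=f(x)$. Put
$$W_vh:=1_{H_v}E_v(1_{H_v}h),\qquad W:=\mathbb E_{v\sim\nu}W_v,\qquad W_S:=\mathbb E_{v\sim S}W_v .$$
These operators are positive semidefinite, $0\le W_v\le E_v$ entrywise, and $\langle1,W1\rangle\ge\varepsilon^4$.

Let $\rho_u(x)$ be the largest agreement with $f$, on the line $x+\mathbb Fu$, of a polynomial of degree at most $k$ that takes the value $f(x)$ at $x$.

Given a level $\delta\le\varepsilon$, list on each line the polynomials of degree at most $k$ with agreement at least $\delta$, putting $g_\ell$ first if $\ell\in\mathcal L$. Assign each point to the first listed polynomial that is correct there. This partitions $\{\rho_u\ge\delta\}$ into *$u$-classes*, at most $2/\delta$ on each line. The part of $H_u$ on a line of $\mathcal L$ is a single class.

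**Lemma 5.2.** *For $\delta,\eta\le\varepsilon$ there is $\delta^+=\mathrm{poly}(\delta\eta)\le\delta$ such that for every direction $u$,*
$$\langle1[\rho_u\ge\delta],\,W1[\rho_u<\delta^+]\rangle\le\eta .$$

*Proof.* We prove the bound for each $W_v$. If $v=u$, the left side is zero. Otherwise apply Lemma 4.2, with error $\eta/2$, to $\{\rho_u\ge\delta\}\cap H_v$ in each plane parallel to $u$ and $v$. If $x$ survives and $y=x+sv\in H_v$, then $f(y)=P_x(y)$. For each of the $O(\delta^{-2}\eta^{-1})$ polynomials $P$ of the plane, the points $y$ with $f(y)=P(y)$ and $\rho_u(y)<\delta^+$ have density at most $\delta^+$. So a small constant times $\delta^2\eta^2$ serves as $\delta^+$. ∎

Given a set $A$, a *$v$-edge* is a pair $(x,s)$ with $x,x+sv\in A\cap H_v$. We write
$$\mathcal E_v[\phi]:=\mathbb E_{x,s}\,1[(x,s)\text{ is a }v\text{-edge}]\,\phi(x,s).$$

**Lemma 5.3.** *There is $\alpha=\varepsilon^{O(1)}$ such that for every $\tau\ll\varepsilon$ there are $\delta=\mathrm{poly}(\tau)$, a set $A$ of points, and a set $S$ of directions with $\nu(S)\ge\alpha$, satisfying:*

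1. *$\Pr_{v\sim S}[\rho_v(x)<\delta]\le\tau$ for every $x\in A$;*
2. *$\mathcal E_v[1]\ge\alpha$ for every $v\in S$;*
3. *$W_S1_A(x)\ge\alpha$ for every $x\in A$;*
4. *for every real function $h$,*
$$\mathbb E_{v\sim S}\,\mathcal E_v\big[|h(x)-h(x+sv)|\big]\ge\alpha\,\mathbb E_{x,y}\,1_A(x)1_A(y)|h(x)-h(y)| .$$

It is important that $\alpha$ does not depend on $\tau$. The proof adapts dependent random choice [Gow98] to a sparse graph.

*Proof.* **A dense kernel.** Take $\theta\ll\tau$ and $\eta=\theta^9$. Define $\delta_0=\varepsilon$ and $\delta_{j+1}=\delta_j^+$ by Lemma 5.2, and put $\delta=\delta_5$ and $R_j^u=\{\rho_u\ge\delta_j\}$. Let $\theta_1\ge\theta_2\ge\cdots$ be the eigenvalues of $W$, with real orthonormal eigenfunctions $\phi_i$, and define
$$M(x,y)=\sum_{\theta_i\ge\theta}\theta_i^2\phi_i(x)\phi_i(y).$$
By Lemma 3.4, $M$ has rank at most $2/\theta^2$, and $\mathbb E_{x,y}M(x,y)^2\le\sum_i4/i^2<7$.

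Let $a$ and $b$ be the indicators of $R_j^u$ and of the complement of $R_{j+2}^u$, viewed also as multiplication operators. Splitting according to whether the middle point lies in $R_{j+1}^u$ gives $\langle a,W^2b\rangle\le2\eta$.

The rows of $aW^2b$ with sum greater than $\sqrt\eta$ therefore have measure at most $2\sqrt\eta$. They are dominated by rows of $(\mathbb E_vE_v)^2$, so they form an operator of norm at most $2\eta^{1/4}+\mathrm{bias}(\nu)$. The other rows form an operator of norm at most $\eta^{1/4}$, by Schur's test. Thus $\|aW^2b\|\le\theta^2$ and $\|aMb\|\le2\theta^2$. The rank bound now gives $\mathbb E\,a(x)M(x,y)^2b(y)\le8\theta^2$.

Put $c_1=\varepsilon^{12}/4$, and call $x,y$ *linked* if $|M(x,y)|\ge c_1$. We have shown that, for independent $x,y$ and every $u$,
$$\Pr[x,y\text{ linked},\ x\in R_j^u,\ y\notin R_{j+2}^u]\le\theta.\tag{5.1}$$

**A random center.** By Jensen's inequality,
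$$\mathbb E_{x,y}M(x,y)\,W1(y)\ge\langle1,W^31\rangle-\theta^3\ge2c_1 .$$
Unlinked pairs contribute at most $c_1$. So by Cauchy–Schwarz, with probability at least $c_1^2/7$ over independent $x,y,v,s$, the points $x,y$ are linked and $y,y+sv\in H_v$. Define
$$S_x=\{u:x\in R_2^u\},\qquad A_x=\big\{y:\nu\{u\in S_x:y\notin R_5^u\}\le\sqrt\theta\big\}.$$
Within the event just described, we bound three failures.

- We have $v\notin S_x$ with probability at most $\theta$, by (5.1) and $H_v\subseteq R_0^v$.
- We have $y\notin A_x$ with probability at most $\sqrt\theta$, by (5.1) and Markov's inequality.
- We have $y+sv\notin A_x$ with probability at most $(\theta+\eta)/\sqrt\theta$. Here we use (5.1) when $y\notin R_4^u$, and Lemma 5.2 otherwise.

Write $e(A,S)=\sum_{v\in S}\nu(v)\langle1_A,W_v1_A\rangle$. It follows that $e(A_x,S_x)\ge c_1^2/8$ for some $x$.

**A minimal pair.** Put $\alpha_1=c_1^2/24$. Among nonempty $A\subseteq A_x$ and $S\subseteq S_x$ with
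$$e(A,S)\ge\alpha_1\mu(A)\big(1+\mu(A)+\nu(S)\big),$$
choose a pair that is minimal under inclusion. Then $\nu(S)\ge\alpha_1$, and $\mu(A)\ge\alpha_1/2$ by Lemma 3.1. Set $\alpha=\alpha_1^2/2$. Item 1 follows from the definition of $A_x$.

Every proper subpair satisfies the reverse inequality. Deleting one direction gives item 2, and deleting one point gives item 3. Comparing $A$ with $B$ and $A\setminus B$ gives $\langle1_B,W_S1_{A\setminus B}\rangle\ge\alpha_1\mu(B)\mu(A\setminus B)$ for all $B\subseteq A$. Integrating over the level sets of $h$ gives item 4. ∎

**Setting parameters.** We fix
$$\alpha\gg\beta\gg\gamma\gg\zeta\gg1/t\gg\tau,\qquad\delta\gg\lambda,\xi,$$
where $t$ is an integer and $\delta,A,S$ come from Lemma 5.3. Classes are taken at level $\delta$ from now on. Put $n=t^2$ and $\delta'=\tau\delta/2$.

By the choice of $C$, the field is $(\xi,k)$-large, and $\nu$ conditioned on any set of mass at least $\alpha/2$ has bias at most $\lambda$. The logarithms of all these parameters are at most $1/\varepsilon$ in absolute value.

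## 6 From planes to cubes

Let $u_1,\dots,u_n\sim S$ be independent.

**Lemma 6.1.** *There are sets $A=A_0\supseteq\dots\supseteq A_n$ and polynomials $F_j^x\in\mathbb F[Y_1,\dots,Y_j]$ $(x\in A_j)$ of individual degree at most $k$, with $A_j$ and $F_j$ determined by $u_1,\dots,u_j$, such that:*

*(a) $F_0^x=f(x)$ and $F_{j+1}^x(Y,0)=F_j^x(Y)$.*

*(b) For $i\le j$, each $x\in A_j$ lies in a $u_i$-class having at least $\delta'q$ points in $A_j$. If $x+su_i$ is one of these points, then $F_j^{x+su_i}(Y)=F_j^x(Y+se_i)$.*

*(c) $\mathbb E\,\mu(A\setminus A_n)\le\sqrt\tau$.*

*Proof.* For every direction $v$, we also maintain a set $B_{j,v}$ of measure at most $j\tau$. Its property is that, on each $v$-class, the map $x\mapsto F_j^x$ restricted to $A_j\setminus B_{j,v}$ is a polynomial of degree at most $k$. Initially $B_{0,v}=\emptyset$.

Let $u=u_{j+1}$. If $u$ repeats an earlier direction, put $A_{j+1}=\emptyset$. This happens for some $j$ with probability at most $n^2\lambda$.

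Otherwise let $A'=(A_j\cap\{\rho_u\ge\delta\})\setminus B_{j,u}$. For each $u$-class $C$, fix a polynomial $G_C$ on its line, of degree at most $k$, that equals $F_j$ on $C\cap A'$. For $x\in C\cap A'$, define
$$F_{j+1}^x=G_C(x+Y_{j+1}u).$$
Then (a) holds, as does the identity in (b) for $i=j+1$. We may take $B_{j+1,u}=B_{j,u}$.

For $v\ne u$, apply Lemma 4.2 with error $\tau$ to $F_j$ on $(A'\cap\{\rho_v\ge\delta\})\setminus B_{j,v}$, in each plane parallel to $u$ and $v$. Use the $G_C$ as the polynomials of the $u$-classes. Add the removed points to $B_{j,v}$ to form $B_{j+1,v}$. A surviving point has $F_{j+1}^x=P_x(x+Y_{j+1}u)$, and $P_x$ is constant on $v$-classes. So the required property is maintained.

Now suppose $v=u_i$ with $i\le j$, and let $x$ survive. We claim that
$$P_x(y+sv)(Y)=P_x(y)(Y+se_i)$$
for all $y\in x+\mathbb Fu$ and all $s$. By induction, this holds when $y$ is a survivor in the $u$-class of $x$ and $y+sv$ is a survivor in the $v$-class of $y$. There are more than $k$ such $y$, and for each there are more than $k$ such $s$. The claim follows by interpolation, and it gives the identity in (b).

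To obtain $A_{j+1}$, remove all the sets $B_{j+1,u_i}$ with $i\le j$ from $A'$. Then repeatedly delete any $u_i$-class, with $i\le j+1$, that has fewer than $\delta'q$ points left. This last step costs at most $\tau$ per direction. By Lemma 5.3(1), the expected loss at each stage is $O(n^2\tau)$, which gives (c). ∎

## 7 The polynomials on cubes have large agreement

For $b\in\mathbb F^t$, write $Ub=\sum_{i\le t}b_iu_i$. For $t\le j\le n$ and $x\in A_j$, define
$$N_j(x)=\{b\in\mathbb F^t:\ x+Ub\in A_j,\ \ F_j^{x+Ub}(Y)=F_j^x(Y+b)\},$$
where $b$ is padded with zeros. Put $N_j(x)=\emptyset$ for $x\notin A_j$.

If $b\in N_j(x)$, then $f(x+Ub)=F_j^x(b)$ and $N_j(x+Ub)=N_j(x)-b$. Hence the involution $(x,b)\mapsto(x+Ub,-b)$ shows:

$(\ast)$ *If $x$ is uniform in $A_j$ and $b$ is uniform in $N_j(x)$, then $x+Ub$ is uniform in $A_j$.*

The sets $N_j(x)$ decrease with $j$. Moving along $u_1,\dots,u_t$ in turn shows that $|N_j(x)|\ge(\delta'q)^t$ on $A_j$. We now remove the exponential loss.

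**Proposition 7.1.** *For some $j$, we have $\mathbb E\,|N_j(x)|/q^t\ge2\beta$, where the expectation is over the directions and a uniform $x$.*

### 7.1 Differences are popular

For given $j$ and given directions, define
$$\kappa(b)=\Pr_x[b\in N_j(x)],\qquad\omega(b)=\mathbb E_x\frac{1[b\in N_j(x)]}{|N_j(x)|},$$
with $0/0=0$. Note that $\sum_b\omega(b)\le1$.

**Lemma 7.2.** *For some $j\in[t,n)$, we have $\mathbb E\sum_b\omega(b)\kappa(b)\ge\alpha^2/10$.*

*Proof.* Call $x$ *stable* at $j$ if $x\in A_{j+1}$ and $|N_{j+1}(x)|\ge|N_j(x)|/2$. A point of $A_n$ is unstable for at most $t\log_2(1/\delta')$ values of $j$. So for some $j$, the unstable part of $A$ has expected measure at most $\alpha/4$. Put $v=u_{j+1}$. By Lemma 5.3(2), the $v$-edges with both ends stable have expected mass at least $\alpha/2$.

Define
$$r_j(x,y)=\frac{|N_j(x)\cap N_j(y)|}{\sqrt{|N_j(x)||N_j(y)|}} .$$
We claim that
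$$\mathcal E_v\big[\,1[x,x+sv\in A_{j+1}]\,/\,r_{j+1}(x,x+sv)\,\big]\le1.\tag{7.1}$$
Write $N=N_{j+1}$. By AM–GM and the symmetry of edges, it is enough to prove this with $|N(x)|/|N(x)\cap N(x+sv)|$ in place of $1/r_{j+1}$.

Fix $s$. For $x\in A_{j+1}$, let $N^s(x)$ be the set of $b$ such that $y=x+sv+Ub$ lies in $A_{j+1}$ and $F_{j+1}^y(Y)=F_{j+1}^x(Y+b+se_{j+1})$. On an edge inside $A_{j+1}$, we have $0\in N^s(x)=N(x+sv)$. Replacing $x$ by $x+Ub$ with $b\in N(x)$ translates both $N(x)$ and $N^s(x)$ by $-b$. So $(\ast)$ gives
$$\mathbb E_x\,1[x\in A_{j+1},\ 0\in N^s(x)]\,\frac{|N(x)|}{|N(x)\cap N^s(x)|}\le1,$$
which proves (7.1).

Between stable points, $r_j\ge r_{j+1}/2$. So Cauchy–Schwarz and (7.1) give
$$\mathbb E\,r_j(x,x+sv)\ge\tfrac12(\alpha/2)^2=\alpha^2/8 .$$

On the other hand, $r_j(x,y)=\sum_bh_b(x)h_b(y)$, where $h_b(x)=1[b\in N_j(x)]\,|N_j(x)|^{-1/2}$. These functions do not depend on $v$. They satisfy $\|h_b\|^2=\omega(b)$ and $(\mathbb Eh_b)^2\le\omega(b)\kappa(b)$. By Lemma 3.1,
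$$\mathbb E\,r_j(x,x+sv)\le\mathbb E\sum_b\omega(b)\kappa(b)+\lambda .\qquad∎$$

Fix this $j$ and write $N=N_j$. For $w\in\mathbb F^t$, define $G_w(x)=\mathbb E_{b\in N(x)}\overline{\chi(w\cdot b)}$ on $A_j$, and $G_w=0$ elsewhere. Then
$$G_w(x+Ub)=\chi(w\cdot b)\,G_w(x)\qquad(b\in N(x)).\tag{7.2}$$
Put $\hat\omega(w)=\sum_b\omega(b)\overline{\chi(w\cdot b)}$, and expand $\kappa(b)=\sum_w\sigma(w)\chi(w\cdot b)$. By $(\ast)$ and (7.2),
$$\hat\omega(w)=\mathbb E_xG_w(x)=\|G_w\|^2\in[0,1],\qquad\sigma(w)=\mathbb E_x\frac{|N(x)|}{q^t}|G_w(x)|^2\ge0 .$$
Also $\sum_w\sigma(w)=\kappa(0)\le1$. Proposition 7.1 asserts that $\mathbb E\,\sigma(0)\ge2\beta$.

### 7.2 Functions that behave like characters along lines

Call a $v$-class $C$ *large* if $|C\cap A|\ge\delta'q$. For $a\in\mathbb F$, consider the functions $g$ that are supported on the sets $C\cap A$ with $C$ large, and that satisfy $g(x+sv)=\chi(as)g(x)$ within each such set. Let $\Pi_{v,a}$ be the orthogonal projection onto these functions. It is a twisted average over each set, so it does not increase the supremum norm. Parseval's identity on each line gives
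$$\sum_a\|\Pi_{v,a}g\|^2\le\|g\|^2/\delta'.\tag{7.3}$$
Say that $(v,a)$ *fits* $g$ if $\|g-\Pi_{v,a}g\|\le\zeta$. In that case
$$\mathcal E_v\big[|g(x+sv)-\chi(as)g(x)|\big]\le2\zeta.\tag{7.4}$$

**Lemma 7.3.** *Let $g$ be supported on $A$, with $|g|\le1$ and $\|g\|\ge\beta$. Suppose that, for $v\sim S$, some pair $(v,a)$ fits $g$ with probability at least $1-\zeta$, and $(v,0)$ fits $g$ with probability at least $\beta$. Then no pair $(v,a)$ with $v\in S$ and $a\ne0$ fits $g$.*

*Proof.* We first find a popular value. The edges in directions for which $(v,0)$ fits have mass at least $\alpha\beta$. Partition $\mathbb C$ by a randomly shifted square grid of side $\gamma/2$. By (7.4), for some shift, edges of mass at least $\alpha\beta-8\zeta/\gamma$ have both values of $g$ in the same cell. Apply Lemma 3.1 to the preimages of the cells in $A$, and sum. This gives $z\in\mathbb C$ such that
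$$B=\{x\in A:|g(x)-z|\le\gamma/2\}\quad\text{has}\quad\mu(B)\ge\alpha\beta/4 .$$

Next we show that $|z|\ge\beta/4$. For $h=|g|$, the left side of Lemma 5.3(4) is at most $3\zeta$, by (7.4). Also $|g|\ge\beta/2$ on a set of measure at least $\beta^2/2$. If $|z|<\beta/4$, then comparing this set with $B$ makes the right side $\Omega(\alpha^2\beta^4)$, a contradiction.

Suppose that $(v,a)$ fits $g$ and $a\ne0$. On the part of $A\cap H_v$ in any line of direction $v$, the function $\Pi_{v,a}g$ is a multiple of $\chi(as)$. The values $\chi(as)$ are equidistributed over the $p$-th roots of unity. Since $|z|\ge\beta/4$, such a multiple is within $2\gamma$ of $z$ for only an $O(\gamma/\beta+1/p)$ fraction of all $s\in\mathbb F$. Hence
$$\mu\{x\in A\cap H_v:|g(x)-z|<\gamma\}=O(\gamma/\beta+1/p+\zeta/\gamma)=O(\gamma/\beta).\tag{7.5}$$

Now apply Lemma 5.3(4) to $h=\min(1,|g-z|/\gamma)$. The left side is $O(\gamma/\beta)$, by (7.4) for the directions that fit with $a=0$ and by (7.5) for those that fit with $a\ne0$. Since $h\le1/2$ on $B$, we obtain
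$$\mu\{x\in A:|g(x)-z|\ge\gamma\}=O\big(\gamma/(\alpha\beta)^2\big).$$
If some $(v,a)$ with $a\ne0$ fitted $g$, then this bound and (7.5) would give $\mu(A\cap H_v)<\alpha$. That contradicts Lemma 5.3(2). ∎

We cannot apply Lemma 7.3 to $G_w$ directly, since we control $G_w$ only in the sampled directions. We therefore replace it by a function that depends on few of them. This is the idea of sample compression [LW86].

**Lemma 7.4.** *With probability at least $1-\beta$, no nonzero $w\in\mathbb F^t$ has both $\hat\omega(w)\ge2\beta$ and at least $2\beta t$ zero coordinates.*

*Proof.* Let $\mathcal G$ consist of the functions $\Pi_{u_{i_r},a_r}\cdots\Pi_{u_{i_1},a_1}1_A$ of norm at least $\beta$, where $r\le\zeta^{-2}$ and all indices lie in $[t]$. By (7.3), each sequence of indices yields at most $(\delta'\beta^2)^{-r}$ such functions. They are independent of the directions with other indices.

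Hoeffding's inequality and a union bound show that, except with probability
$$(t/\delta'\beta)^{O(\zeta^{-2})}e^{-\zeta^2t/4}\le\beta/2,$$
the following holds for all $g\in\mathcal G$. Each of the two events in Lemma 7.3 has frequency, among $u_1,\dots,u_t$, within $\zeta$ of its probability. By Markov's inequality, we may also assume that $\mu(A\setminus A_j)\le\tau^{1/4}$.

Let $w$ have both properties. By (7.2) and Lemma 6.1(b), for each $i\le t$ we can move $G_w$ into the range of $\Pi_{u_i,w_i}$ by giving it values of modulus at most $1$ on $A\setminus A_j$. So $\|G_w-\Pi_{u_i,w_i}G_w\|\le\tau^{1/8}$.

Start with $g=1_A$. While some $(u_i,w_i)$ does not fit $g$, replace $g$ by $\Pi_{u_i,w_i}g$. Each step lowers $\|g\|^2$ by more than $\zeta^2$, so there are at most $\zeta^{-2}$ steps. Each step changes $\langle g,G_w\rangle$ by at most $\tau^{1/8}$, and its initial value is $\hat\omega(w)\ge2\beta$. So the final $g$ has norm at least $\beta$ and lies in $\mathcal G$.

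Every pair $(u_i,w_i)$ fits this $g$, and $w_i=0$ for at least a $2\beta$ fraction of the indices. Thus the hypotheses of Lemma 7.3 hold, and it gives $w=0$. ∎

### 7.3 Proof of Proposition 7.1

Let $z(w)$ be the fraction of zero coordinates of $w$. Then
$$\sum_w\sigma(w)\hat\omega(w)z(w)=\sum_b\omega(b)\,\mathbb E_{i\in[t],\,s\in\mathbb F}\,\kappa(b+se_i).\tag{7.6}$$
If $b\in N(x)$ and both $x$ and $x-su_i$ lie in $A_j\cap H_{u_i}$, then $b+se_i\in N(x-su_i)$. Using Lemma 5.3(3), we get
$$\mathbb E_{i,s}\,\kappa(b+se_i)\ge\mathbb E_x\,1[b\in N(x)]\,\mathbb E_iW_{u_i}1_{A_j}(x)\ge\alpha\kappa(b)-\|\mathbb E_iW_{u_i}1_{A_j}-W_S1_A\|_1 .$$
The last norm has expectation at most $t^{-1/2}+\sqrt\tau$. By Lemma 7.2, the expectation of (7.6) is therefore at least $\alpha^3/20$.

The terms with $\hat\omega(w)<2\beta$ or $z(w)<2\beta$ contribute at most $2\beta$ in total. By Lemma 7.4, $\mathbb E\,\sigma(0)\ge\alpha^3/20-3\beta\ge2\beta$. ∎

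## 8 The low-degree test

Put $L=\lceil8/\beta\rceil$ and $K=Lk$.

### 8.1 Lists that pass the test

**Lemma 8.1.** *There are multisets $\Gamma(x)$, each of at most $L$ field elements, such that:*

*(a) $\Pr_x[x\in A,\ f(x)\in\Gamma(x)]\ge\beta^4$.*

*(b) $\Gamma(x)$ has a repeated element with probability at most $\gamma$.*

*(c) Each line $\ell$ has a multiset $\Gamma_\ell$ of at most $L$ polynomials of degree at most $k$. For $v\sim S$, uniform $x$ and $\ell=x+\mathbb Fv$, their values at $x$ form $\Gamma(x)$ with probability at least $1-\gamma$.*

*Proof.* Let $i\le t$, and let $P$ be an $i$-variate polynomial of individual degree at most $k$. Let $a_x(P)$ be the fraction of $b\in\mathbb F^i$ with $x+Ub\in A$ and $f(x+Ub)=P(b)$. Choose $\theta$ uniformly in $[\beta/2,\beta]$, and put
$$\Lambda_i(x)=\{P:a_x(P)>\theta\},\qquad\Psi_i=\mathbb E\sum_{P\in\Lambda_i(x)}(a_x(P)-\theta).$$
By Lemma 3.2, at most $L$ polynomials have $a_x(P)\ge\beta/4$. We have $\Psi_0\le1$, and $\Psi_t\ge\beta$ by Proposition 7.1.

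For uniform $s$, let $y=x+su_{i+1}$, and let $\Lambda'$ be the multiset of slices $P(\cdot,s)$ with $P\in\Lambda_{i+1}(x)$. Since $\mathbb E_s\,a_y(P(\cdot,s))=a_x(P)$,
$$\Psi_i-\Psi_{i+1}=\mathbb E\Big[\sum_{R\in\Lambda_i(y)}(a_y(R)-\theta)-\sum_{R\in\Lambda'}(a_y(R)-\theta)\Big].$$
The slices are distinct except with probability $L^2k/q$. When they are distinct, the bracket equals $\sum_{R\in\Lambda_i(y)\triangle\Lambda'}|a_y(R)-\theta|$, which is nonnegative. Hence every $\Psi_i$ is at least $\beta/2$, and for some $i<t$ this sum has expectation $O(1/t)$.

The probability that some $R$ has $|a_y(R)-\theta|\le t^{-1/2}$ is $O(t^{-1/2}\beta^{-2})$. So, for this $i$, we have $\Lambda_i(y)=\Lambda'$ except with probability $O(t^{-1/2}\beta^{-2})$. Also $\Lambda_i(x)\ne\emptyset$ with probability at least $\beta/2L$. By averaging, we can fix $\theta,u_1,\dots,u_i$ so that $\Pr[\Lambda_i(y)\ne\Lambda']\le\gamma$ and $\Pr[\Lambda_i(x)\ne\emptyset]\ge\beta/4L$.

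Let $\Gamma(x)=\{P(0):P\in\Lambda_i(x)\}$. Then $\Gamma(x+Ub)=\{P(b):P\in\Lambda_i(x)\}$ for all $b\in\mathbb F^i$. This gives (a), and (b) follows from the Schwartz–Zippel lemma. For (c), choose the best base point $x$ on each line, and use the polynomials $P(0,\cdot)$ with $P\in\Lambda_{i+1}(x)$. ∎

### 8.2 A dimension-free low-error analysis

The next proof corrects the function repeatedly, in the spirit of [BSVW03, DDHR20].

**Lemma 8.2.** *Let $h$ be vector-valued, with $\mathbb E_{v\sim S}\,\mathrm{dist}(h,\mathcal C_K(\{v\}))\le\gamma$. Then $h$ is $O(\gamma)$-close to a member of $\mathcal C_K(S')$, for some $S'\subseteq S$ with $\Pr_{v\sim S}[v\notin S']=O(\gamma)$.*

*Proof.* Let $h_v\in\mathcal C_K(\{v\})$ be nearest to $h$, and put $B_v=\{h\ne h_v\}$ and $\gamma_0=\mathbb E_v\mu(B_v)$. Discard the $O(\gamma_0)$ fraction of directions with $\mu(B_v)>1/400$. We claim that for independent $u,v$ among the rest,
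$$\mathbb E\,\mathrm{dist}(h_u,h_v)=O(\lambda\gamma_0).$$
By Lemma 3.1 and Chebyshev's inequality, the four functions
$$E_vE_u1_{B_u},\quad E_uE_v1_{B_v},\quad E_v1_{B_u},\quad E_u1_{B_v}$$
are all at most $1/200$ at $x$, except with probability $O(\lambda\gamma_0)$ over $u,v,x$. We show that in this case $h_u(x)=h_v(x)$. We may assume $u\ne v$.

On the plane through $x$ parallel to $u$ and $v$, Lemma 3.3(b) gives a polynomial $P$ within distance $1/10$ of $h$. Call a $u$-line *wrong* if $h_u$ and $P$ differ on it, and likewise for $v$-lines. On a wrong line, $h$ differs from $P$ on at least a $0.45$ fraction of points, because $P$ is no nearer to $h$ than the line's own polynomial. So at most a quarter of the lines in each direction are wrong. It follows that a wrong $u$-line has at least a $0.2$ fraction of its points in $B_v$, and symmetrically. Thus neither line through $x$ is wrong, and $h_u(x)=P(x)=h_v(x)$.

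By the claim, some $h_u$ is $O(\gamma_0)$-close to $h$ and has average distance at most $\gamma_0/2$ from the spaces $\mathcal C_K(\{v\})$. Replace $h$ by $h_u$ and repeat with the remaining directions. The changes and the discarded masses are bounded by geometric series, so the bias stays at most $\lambda$. There are finitely many functions and sets of directions, so the average distance eventually becomes zero. ∎

### 8.3 Factoring

Say that a polynomial monic in $Z$ *splits* if it is a product of distinct factors $Z-R$, with each $R$ a polynomial in the other variables.

**Lemma 8.3.** *Let $Q\in\mathbb F[T,Y_1,\dots,Y_j,Z]$ be monic in $Z$ of degree at most $L$, and have degree at most $K$ in each other variable. Suppose that $Q(T,0,Z)$ splits, and that $Q(a,Y,Z)$ splits for at least $q/2$ values $a\in\mathbb F$. Then $Q$ splits.*

*Proof.* Let $Q_i$ be $Q$ with $Y_{i+1},\dots,Y_j$ set to zero. Assume that $Q_{i-1}$ splits. Let $Q'$ be an irreducible factor of $Q_i$ over $\mathbb F(Y_1,\dots,Y_{i-1})$, monic in $Z$.

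On the line $Y_i=0$, the factor $Q'$ has a polynomial root $h(T)$. Since the polynomials are monic, all polynomial roots here have individual degree at most $K$. For at least $q/2-L^2K$ values $a$, the polynomial $Q(a,Y,Z)$ splits and $Q(a,0,Z)$ has distinct roots. On each such line $T=a$, the factor $Q'$ has a polynomial root through the simple root $h(a)$.

Lemma 4.1, with degree parameter $K$ and $D=LK$, shows that $Q'$ is linear in $Z$. By Gauss's lemma, $Q_i$ splits. ∎

*Proof of Proposition 5.1.* Regard $Q_0(x,Z)=\prod_{z\in\Gamma(x)}(Z-z)$ as a vector-valued function of $x$. By Lemmas 8.1(c) and 8.2, it is $O(\gamma)$-close to some $Q\in\mathcal C_K(S')$.

Call a line *good* if the members of $\Gamma_\ell$ are distinct and $Q=\prod_{g\in\Gamma_\ell}(Z-g)$ on the whole line. Both sides have degree at most $K$ along the line. So by Lemma 8.1(b,c), all but an $O(\gamma)$ fraction of lines are good. After discarding a further $O(\gamma)$ fraction of directions, we obtain a set $S^*$ such that at least $9/10$ of the lines in each direction of $S^*$ are good.

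By Lemma 3.1, a nonzero member of $\mathcal C_K(S^*)$ is nonzero on at least $9/10$ of the points. The highest nonzero $Z$-coefficient of $Q$ therefore equals $1$ at most points, and hence everywhere. So $Q$ is monic of some degree $d\le L$, and $d\ge1$ by Lemma 8.1(a).

**Splitting $Q$ globally.** For $v_1,\dots,v_j\in S^*$, the function $Q(x+\sum Y_iv_i,Z)$ is given by a unique polynomial of degree at most $K$ in each $Y_i$. Let $X_j$ be the set of $x$ for which this polynomial splits. We choose linearly independent $v_1,\dots,v_m$ so that $\mu(X_j)\ge3/4$ for all $j$. This bound holds for $j=0$.

Given $j<m$, Lemma 3.1 provides $v_{j+1}\in S^*$, outside the span of the earlier vectors, such that $E_{v_{j+1}}1_{X_j}$ has variance at most $2\lambda$. By Lemma 8.3, $x\in X_{j+1}$ whenever its $v_{j+1}$-line is good and $E_{v_{j+1}}1_{X_j}(x)\ge1/2$. Hence $\mu(X_{j+1})\ge9/10-32\lambda\ge3/4$. At $j=m$, we obtain
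$$Q(x,Z)=\prod_{i\le d}(Z-P_i(x))\qquad\text{on all of }\mathbb F^m .$$

**The roots lie in $\mathcal C_k(S^*)$.** Let $v=\sum c_iv_i\in S^*$. By Lemma 8.3, applied at a point of a good $v$-line, the polynomial representing $Q(\sum Y_iv_i+Tv,Z)$ splits. It is invariant under $(T,Y)\mapsto(T+a,Y-ac)$ for $a\in\mathbb F$. The $p$-group $(\mathbb F,+)$ thus permutes its $d<p$ roots, and so fixes each one. Each root therefore represents a function $P_i(\sum Y_lv_l+Tv)$. This shows that $P_i\in\mathcal C_K(S^*)$.

For $e>k$, the coefficient of $T^e$ in $P_i(x+Tv)$ is a linear combination of translates of $P_i$, so it also lies in $\mathcal C_K(S^*)$. It vanishes on every good $v$-line $\ell$, because $P_i|_\ell\in\Gamma_\ell$ there. Hence it is zero, and $P_i\in\mathcal C_k(S^*)$.

**Returning to $f$.** By Lemma 8.1(a), some root $P$ equals $f$ on a set $B\subseteq A$ with $\mu(B)\ge\beta^6$. Lemma 5.3(3) gives $\mathbb E_{v\sim S}\,\mu(B\cap H_v)\ge\alpha\beta^6$. A line $\ell\in\mathcal L$ with direction $v\in S^*$ and $g_\ell\ne P|_\ell$ contains at most $k$ points of $B\cap H_v$. Therefore
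$$\Pr[\ell\in\mathcal L,\ g_\ell=P|_\ell]\ge\nu(S)\big(\alpha\beta^6-O(\gamma)-k/q\big)\ge\beta^7 .$$
Finally, $\nu(S^*)\ge\alpha/2$. ∎

### 8.4 Proofs of Theorem 1.1 and Corollary 1.2

*Proof of Theorem 1.1.* Start with an empty list. Let $\mathcal L$ consist of the lines with $\mathrm{agree}(f|_\ell,g_\ell)\ge\varepsilon/2$ on which $g_\ell$ is not the restriction of a listed polynomial. While $\Pr[\ell\in\mathcal L]\ge\varepsilon/2$, add the polynomial given by Proposition 5.1, applied with $\varepsilon/2$. This stops after $r\le\varepsilon^{-c}$ steps, and the displayed inequality then holds. Each $S_i$ spans $\mathbb F^m$ because $\nu(S_i)>\mathrm{bias}(\nu)$, so $\deg P_i\le mk$.

Let $B_i=\{f=P_i\}$. By Lemma 3.1, the acceptance probability is at most
$$\varepsilon+\mathbb E_{v,x}\max_iE_v1_{B_i}(x)\le\varepsilon+\max_i\mu(B_i)+\sqrt{r\cdot\mathrm{bias}(\nu)}\le2\varepsilon+\max_i\mu(B_i).\qquad∎$$

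*Proof of Corollary 1.2.* Put $\lambda=\varepsilon^C$ and $r=\lceil2m/\lambda\rceil$, and assume $q\ge(e/\lambda)^2$. A given hyperplane contains at least $\lambda r$ of $r$ random directions with probability at most $(e/\lambda q)^{\lambda r}\le q^{-m}$. There are fewer than $q^m$ hyperplanes, so some choice has bias at most $\lambda$. For the explicit set, a hyperplane contains at most $m-1$ of the vectors $(1,a,\dots,a^{m-1})$. ∎

## 9 Counterexamples and the total degree

*Proof of Theorem 1.3.* Index the $m$ coordinates by $s<j<n$. Define
$$f(x)=\sum_{s<j<n}x_j^{\,p^j},\qquad u_a=\big(a^{p^{n-j}}\big)_{s<j<n},$$
and let $\nu$ be the distribution of the direction of $u_a$ for uniform $a\ne0$.

A nonzero linear form evaluated at $u_a$ is a nonzero polynomial in $a$, of degree at most $q/p^{s+1}$, that vanishes at $0$. So $\mathrm{bias}(\nu)\le p^{-s-1}\le1/k$.

Let $\mathrm{Tr}$ be the trace from $\mathbb F_q$ to $\mathbb F_p$. Since $f$ is additive and $a^q=a$,
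$$f(x+Tu_a)=f(x)+a\sum_{s<j<n}T^{p^j}=f(x)+a\,\mathrm{Tr}(T)-a\sum_{j=0}^{s}T^{p^j}.$$
On the $1/p$ fraction of each test line where $\mathrm{Tr}(T)=0$, this equals a polynomial of degree $p^s=k$.

On a line parallel to the coordinate axis $j=n/2$, the function $f$ is $T^{\sqrt q}$ plus a constant. A polynomial of degree less than $\sqrt q$ agrees with it at no more than $\sqrt q$ points of each such line. ∎

*Proof of Proposition 1.4.* (a) Forms of degree $d$ make up a space of dimension $\binom{d+m-1}{m-1}$. Having degree at most $k$ in one direction imposes $\binom{d-k+m-2}{m-1}$ linear conditions. The ratio of the second number to the first is
$$\prod_{i=1}^{m-1}\Big(1-\frac{k+1}{d+i}\Big)\le\exp\Big(-\frac{(k+1)(m-1)}{d+m-1}\Big)<\frac1r .$$
So some nonzero form satisfies the conditions for all $r$ directions.

(b) Use coordinates in which $P_i$ has individual degree at most $k$, and suppose that $\deg P_i>k$. Take a monomial $X^e$ of top degree and a set $J$ of variables with $k<\sum_{j\in J}e_j\le2k$. Take the Hasse derivative of $P_i$ of order $e_j$ in each variable $j\notin J$. It has degree exactly $\sum_{j\in J}e_j$. It is also a linear combination of translates of $P_i$, so it lies in $\mathcal C_k(S_i)$. Its top homogeneous part therefore vanishes on $S_i$, which contradicts $\nu(S_i)\ge\varepsilon^c$. ∎
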